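\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cnv}[thm]{Convention}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ot}{\mathcal{O}_2}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\spec}{\mathrm{sp}}
\newcommand{\card}{\mathrm{card}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\bu}{\bullet}
\newcommand{\tz}{\tilde{z}}

\title[Outer actions on exact simple C*-algebras]{Outer actions of finite
groups on arbitrary exact simple C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
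\subjclass[2020]{Primary 46L55; Secondary 46L40, 46L67.}

\begin{document}

\setcounter{section}{-1}

\begin{abstract}
Let $B$ be an infinite dimensional simple separable unital exact C*-algebra.
With no hypothesis on comparison, $\mathcal{Z}$-stability, or central
sequences, we prove the following three existence theorems.
\begin{itemize}
\item
Every countable exact group has an outer cocycle action on $B$, and so
embeds in $\Out (B)$. Every finite group $G$ has an outer action on
$M_{\card (G)} (B)$.
\item
If $B$ has Property~(SP), every finite group has an outer action on $B$ itself.
\item
For every compact metrizable group $G$, the algebra $B$ is the fixed point
algebra of an outer action of $G$ on a simple unital C*-algebra.
\end{itemize}
All three come from one construction for compact quantum groups.
The corresponding statements for factors of type $\mathrm{II}_1$ are false.
\end{abstract}

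\maketitle

\section{Introduction}\label{Sec:Intro}

Phillips introduced the tracial Rokhlin property in~\cite{Ph} because few
actions of finite groups have the Rokhlin property of~\cite{Iz}. The weaker
condition holds in many natural examples, and crossed products by such
actions inherit tracial rank zero (Theorem~2.6 of~\cite{Ph}). For
$\mathcal{Z}$-stable nuclear C*-algebras, the subject now includes
equivariant $\mathcal{Z}$-stability~\cite{OA} and a classification theorem
for strongly outer actions~\cite{CL}.

Outside that class, the question of scarcity comes back. Many simple
C*-algebras have no actions with the tracial Rokhlin property
(Remark~\ref{R:NoRokhlin}). Below all the Rokhlin type conditions lies
outerness (Lemma~1.5 of~\cite{Ph}), which is what makes the crossed product
simple~\cite{Ks}. Can a simple C*-algebra be so rigid that even outer actions
of finite groups are impossible? For von Neumann algebras the answer is yes.
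There are factors of type $\mathrm{II}_1$ with separable predual and no outer
automorphisms~\cite{IPP}, and ones with no nontrivial finite index subfactors
or extensions~\cite{Va}.

We show that separable exact C*-algebras behave in the opposite way. Let $B$
be any infinite dimensional simple separable unital exact C*-algebra. We prove:
\begin{itemize}
\item
Every countable exact group $\Gamma$ has an outer cocycle action on $B$ by
approximately inner automorphisms. Thus $\Gamma$ embeds in $\Out (B)$ and has
an outer action on $B \otimes \Kc (l^2 (\Gamma))$ (Corollary~\ref{C:Discrete}).
\item
A finite group $G$ has an outer action on $B$ itself as soon as $C^* (G)$
embeds in $B$. This covers all $G$ when $B$ has Property~(SP), and
$G = \Z / 2 \Z$ when $B$ has a nontrivial projection (Theorem~\ref{T:Genuine}).
\item
For every compact metrizable group $G$, there is an outer action of $G$ on a
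simple separable unital C*-algebra $A$ with fixed point algebra $B$ and with
$B' \cap A = \C$. If $G$ is finite, $B$ is stably isomorphic to the crossed
product (Corollary~\ref{C:Compact}).
\end{itemize}
The last statement solves the inverse Galois problem over every such base
algebra. Its generalization to compact quantum groups,
Theorem~\ref{T:Main}, is the main result. It applies to the algebras of
Villadsen~\cite{Vi}, to R{\o}rdam's algebra with a finite and an infinite
projection~\cite{Rr1}, and to all simple reduced C*-algebras of infinite exact
groups.

Earlier existence theorems are of two kinds. If $B$ is $\mathcal{Z}$-stable,
Bernoulli shifts on tensor powers of $\mathcal{Z}$ give outer actions, and
Curda, Hua, and Slutsky~\cite{CHS} use them to realize $B$ as a crossed
product by certain torsion free groups. For a general simple separable
C*-algebra, the homogeneity theorem of Kishimoto, Ozawa, and Sakai~\cite{KOS}
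gives outer automorphisms, but imposes no relations on them. We know of no
earlier proof, even for nuclear $B$, that $\Out (B)$ always has a nontrivial
element of finite order.

Here is the idea for $\Z / 2 \Z$. We look for unitaries $u_n \in B$ such that
both $\Ad (u_n)$ and $u_n^2$ converge. Conjugating $u_n$ by a sufficiently
central unitary hardly changes either one. The inductive hypothesis is that,
relative to a given finite set, $u_n$ is almost indistinguishable from $- u_n$
at all matrix levels. After embedding $B$ in $\Ot$, this gives an almost
central path of unitaries which carries $u_n$ close to $- u_n$. Running through
the path twice produces a family which is exactly symmetric, relative to as
many new elements as we like. We then put this family back into $B$ along a
cone.

Several ingredients are borrowed. Building limits of inner automorphisms from
excision of pure states~\cite{AAP} follows~\cite{KOS}. The cones in
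Section~\ref{Sec:Cones} come from Voiculescu's argument in~\cite{Vo}, and are
related to the central sequences of Ando and Kirchberg~\cite{AK}.
Lemma~\ref{L:Path} combines the uniqueness argument of Kirchberg and
Phillips~\cite{KP} with a homotopy of the kind used by Haagerup and
R{\o}rdam~\cite{HR}. The final deduction of simplicity follows~\cite{Ks}. The
inductive hypothesis and the doubling construction of Section~\ref{Sec:Step}
appear to be new.

The results have three limits. We do not know whether exactness of $B$ is
needed. When $B$ has no nontrivial projections, we get cocycle actions on $B$
but not genuine ones (Remark~\ref{R:Cocycle}). We also make no progress on the
main permanence problem left in the line of~\cite{Ph}, whether crossed
products of nuclear C*-algebras by finite groups preserve the Universal
Coefficient Theorem.

Section~\ref{Sec:Cones} shows how to map a cone back into $B$.
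Section~\ref{Sec:Frames} formulates the inductive hypothesis, and
Section~\ref{Sec:Step} carries out the induction. The main theorem is proved
in Section~\ref{Sec:Main} and applied to groups in Section~\ref{Sec:Groups}.

All C* tensor products are minimal, and $\odot$ is the algebraic tensor
product. Inclusions are unital. We abbreviate ``unital completely positive''
to ``ucp''. Maps are applied to matrices entrywise, and an element of an
algebra is identified with the corresponding scalar matrix over it. We write
$C_{\infty} = l^{\infty} (C) / c_0 (C)$, and $C_{\omega}$ for the norm
ultrapower along a fixed free ultrafilter. For $y \in M_d (C)$ and
$z \in M_d (C')$, we define $y \bu z \in M_d (C \otimes C')$ by
\[
(y \bu z)_{i, j} = \sum_{l = 1}^d y_{i, l} \otimes z_{l, j}.
\]
It is unitary if $y$ and $z$ are. Standard facts on exactness, nuclearity, and
completely positive maps, as well as Voiculescu's theorem, can be found
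in~\cite{BO}.

\section{Mapping cones into a simple C*-algebra}\label{Sec:Cones}

This section shows that a path in a larger nuclear algebra, starting in $B$,
can be approximately copied into $B$. We first record the results we take from
the literature.

\begin{thm}\label{T:Known}
\begin{enumerate}
\item\label{K:1}
Every separable unital exact C*-algebra embeds unitally in $\Ot$, and
$\Ot \otimes \Ot \cong \Ot$.
\item\label{K:2}
If $T \colon \Ot \to \Ot$ is ucp, there are isometries $s_m \in \Ot$ such that
$s_m^* a s_m \to T (a)$ for all $a \in \Ot$.
\item\label{K:3}
Let $V$ be an operator system in a unital C*-algebra $C$, and let
$S \colon V \to M_N$ be unital, selfadjoint, and bounded. Then there is a ucp
map $T \colon C \to M_N$ with
$\| T |_V - S \| \leq \| \id_{M_N} \otimes S \| - 1$.
\item\label{K:4}
The unitary groups of $M_d (\Ot)$ and of $C (\T) \otimes \Ot$ are path connected.
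\end{enumerate}
\end{thm}

\begin{proof}
Parts (\ref{K:1})--(\ref{K:3}) are in~\cite{KP}. For~(\ref{K:3}) one also uses
Smith's lemma, that $\| S \|_{\mathrm{cb}} = \| \id_{M_N} \otimes S \|$.
Part~(\ref{K:4}) holds because the unitary group of $M_d (\Ot) \cong \Ot$ has
trivial homotopy groups~\cite{Zh}.
\end{proof}

\begin{lem}\label{L:Cone}
Let $K$ be a separable unital C*-algebra, and let $B \subset K$ be an infinite
dimensional simple subalgebra. Then there is a completely positive contraction
$\mu \colon K \to B_{\omega}$ such that $\spec (\mu (1)) = [0, 1]$ and
\[
\mu (k) \mu (l) = \mu (k l) \mu (1), \qquad b \mu (k) = \mu (b k)
\]
for all $k, l \in K$ and $b \in B$.
\end{lem}

\begin{proof}
Let $S$ be a finite subset of the unit ball of $K$, and let $\ep > 0$. It is
enough to find a completely positive map $\mu \colon K \to B$ with
$\| \mu \| < 1 + \ep$, such that both equations hold to within $3 \ep$ for
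$k, l \in S$ and $b \in S \cap B$, and such that every point of $[0, 1]$ is
within $2 \ep$ of $\spec (\mu (1))$.

Let $\pi_0$ be a unital representation of $K$ on a separable Hilbert space. A
quasicentral approximate identity for the compact operators provides a
positive finite rank operator $T_0$ of norm~$1$ with
$\| [T_0, \pi_0 (k)] \| < \ep$ for $k \in S$. Choose $n > 1 / \ep$, and set
\[
\pi = \bigoplus_{j = 1}^n \pi_0, \qquad
T = \bigoplus_{j = 1}^n (j / n)^{1/2} T_0.
\]
Every point of $[0, 1]$ is within $\ep$ of a nonzero eigenvalue of $T^2$. Let
$\rho$ be an irreducible representation of $B$ on a Hilbert space $H$. Unital
representations of $B$ are faithful, and their ranges contain no nonzero
compact operators. By Voiculescu's theorem, we may therefore assume that $\pi$
acts on $H$ and that $\| \pi (b) - \rho (b) \| < \ep$ for $b \in S \cap B$.

Let $H_0 \subset H$ be a finite dimensional subspace containing the ranges of
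$T$ and of $\rho (b) T$ for $b \in S \cap B$. Using an orthonormal basis
$\xi_1, \ldots, \xi_N$ of $H_0$, regard operators supported on $H_0$ as scalar
matrices. Fix a unit vector $\xi \in H$, and use Kadison's transitivity
theorem to find $c_i \in B$ with $\rho (c_i) \xi = \xi_i$. Pure states can be
excised~\cite{AAP}, so there are positive $g_m \in B$ of norm~$1$ such that
\[
\| g_m c g_m - \langle \rho (c) \xi, \xi \rangle g_m^2 \| \to 0
\]
for all $c \in B$. In particular, $\rho (c) \xi = 0$ implies $c g_m \to 0$.
Hence the row matrices $\Lambda_m = (c_1 g_m, \ldots, c_N g_m)$ satisfy
\[
\Lambda_m^* \Lambda_m - g_m^2 1_N \to 0, \qquad
b \Lambda_m T - \Lambda_m \rho (b) T \to 0
\]
for $b \in S \cap B$. Note that $\| \Lambda_m \| \to 1$.

Define $\mu_m (k) = \Lambda_m T \pi (k) T \Lambda_m^*$. Up to terms which tend
to zero, the differences $\mu_m (k) \mu_m (l) - \mu_m (k l) \mu_m (1)$ and
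$b \mu_m (k) - \mu_m (b k)$ are
\[
\Lambda_m g_m \big( T \pi (k) [T^2, \pi (l)] T \big) g_m \Lambda_m^*
\quad \text{and} \quad
\Lambda_m \big( \rho (b) T - T \pi (b) \big) \pi (k) T \Lambda_m^*.
\]
In each case the scalar matrix in the middle has norm less than $2 \ep$. The
nonzero spectrum of $\mu_m (1)$ is that of $T \Lambda_m^* \Lambda_m T$. This
element is asymptotic to $T^2 \otimes g_m^2$, whose spectrum contains the
nonzero eigenvalues of $T^2$. So $\mu_m$ works for large $m$.
\end{proof}

\begin{prp}\label{P:Return}
In Lemma~\ref{L:Cone}, assume also that $K$ is simple and nuclear. Set
\[
Z = \{ f \in C ([0, 2], K) \colon f (0) \in B \},
\]
and identify $B$ with the constant functions in $Z$. Then there are ucp maps
$\theta_m \colon Z \to B$ and $\sigma_m \colon K \to C ([0, 2], K)$ such that:
\begin{enumerate}
\item
$\| \theta_m (f g) - \theta_m (f) \theta_m (g) \| \to 0$ for all $f, g \in Z$.
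\item
$\theta_m (b) \to b$ for all $b \in B$.
\item
$\sigma_m (\theta_m (f)) \to f$ for all $f \in Z$. In particular,
$\| \theta_m (f) \| \to \| f \|$.
\end{enumerate}
\end{prp}

\begin{proof}
Set $J = C_0 ((0, 2], K)$. The map $\mu$ of Lemma~\ref{L:Cone} has order zero.
By~\cite{WZ}, there is a homomorphism $\Theta_0 \colon J \to B_{\omega}$ which
sends the function $t \mapsto \frac{t}{2} k$ to $\mu (k)$. It satisfies
$b \Theta_0 (f) = \Theta_0 (b f)$. Therefore $\Theta (b + f) = b + \Theta_0 (f)$,
for $b \in B$ and $f \in J$, defines a unital homomorphism
$\Theta \colon Z \to B_{\omega}$. Since $K$ is simple and
$\spec (\mu (1)) = [0, 1]$, the map $\Theta_0$ is injective. Since $J$ is
essential in $Z$, so is $\Theta$.

We claim that $\Theta$ has a ucp lift to $l^{\infty} (B)$. By the Choi--Effros
theorem, $\Theta_0$ has a completely positive contractive lift $\psi$. For
$g \in C_0 ((0, 2])$ with $0 \leq g \leq 1$, the ucp map
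\[
f \mapsto \psi (g f) + (1 - \psi (g))^{1/2} f (0) (1 - \psi (g))^{1/2}
\]
lifts $f \mapsto \Theta (g f + (1 - g) f (0))$. The latter maps converge
pointwise to $\Theta$ as $g$ runs through an approximate identity. Liftable
ucp maps on a separable algebra form a point norm closed set (Theorem~6
of~\cite{Ar}), and the claim follows. Let $(\theta_m)$ be such a lift. It
satisfies (1) and~(2) along $\omega$.

Let $V \subset Z$ be a finite dimensional operator system, and let $\ep > 0$.
By nuclearity of $C ([0, 2], K)$, there are ucp maps $\alpha \colon Z \to M_N$
and $\beta \colon M_N \to C ([0, 2], K)$ with
$\| (\beta \circ \alpha - \id) |_V \| < \ep$. Because $\Theta$ is injective,
$\lim_{m \to \omega} \| \theta_m (w) \| = \| w \|$, uniformly for $w$ in the
unit ball of $M_N (V)$. So $S_m = \alpha \circ (\theta_m |_V)^{-1}$ is defined
for $\omega$-almost all $m$, and
$\lim_{m \to \omega} \| \id_{M_N} \otimes S_m \| = 1$. Let
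$T_m \colon K \to M_N$ be the ucp map which Theorem~\ref{T:Known}(\ref{K:3})
assigns to $S_m$. Then
$\| (\beta \circ T_m \circ \theta_m - \id) |_V \| < 2 \ep$ for $\omega$-almost
all $m$. Since $Z$ is separable, a diagonal selection gives the required
sequences.
\end{proof}

\section{Frames and approximate absorption}\label{Sec:Frames}

Here we set up a language which treats compact and discrete groups together.
We then state the inductive hypothesis and derive its one consequence.

\begin{cnv}\label{Cv}
From now on, $B$ is an infinite dimensional simple separable unital exact
C*-algebra. Also, $(Q, \Delta)$ is a compact quantum group~\cite{Wo} such that
$Q$ is separable and exact and the Haar state $h$ is faithful. Thus
$\Delta \colon Q \to Q \otimes Q$ is an injective coassociative unital
homomorphism, and
\[
(h \otimes \id) (\Delta (q)) = (\id \otimes h) (\Delta (q)) = h (q) 1.
\]
We fix a sequence of unitary representations $z_k \in M_{d_k} (Q)$, so that
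$\Delta (z_k) = z_k \bu z_k$, in which every irreducible representation occurs
up to equivalence. Their entries span a dense Hopf *-algebra $Q_0 \subset Q$.
\end{cnv}

Two cases are used in Section~\ref{Sec:Groups}. In the first, $Q = C (G)$ for a
compact metrizable group $G$, and the $z_k$ run through its irreducible
representations. In the second, $Q = C^*_{\mathrm{r}} (\Gamma)$ for a countable
exact group $\Gamma$, with $\Delta (\lambda_g) = \lambda_g \otimes \lambda_g$,
and the $z_k$ run through the unitaries $\lambda_g$. Repetitions are allowed.

\begin{dfn}\label{D:Frame}
An \emph{$n$-frame} in a unital C*-algebra $C$ is a tuple
$u = (u_1, \ldots, u_n)$ of unitaries $u_k \in M_{d_k} (C)$. We write $u \bu z$
for the $n$-frame $(u_k \bu z_k)_{k \leq n}$ in $C \otimes Q$.
\end{dfn}

Let $P$ be the unital *-algebra generated by $B$ and the entries of
$d_k \times d_k$ matrices $X_k$, for $k \geq 1$, subject only to the relations
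which make each $X_k$ unitary. Let $P_n$ be the subalgebra generated by $B$ and
the entries of $X_1, \ldots, X_n$. If $u$ is an $n$-frame in $C \supset B$, we
write $r \mapsto r (u)$ for the homomorphism $P_n \to C$ which fixes $B$ and
sends $X_k$ to $u_k$. Taking the supremum over all $C$ and $u$ gives a
C*-seminorm $\| r \|_{\max} = \sup \| r (u) \|$, in which $P$ is separable.

The formulas $\delta (b) = b \otimes 1$ and $\delta (X_k) = X_k \bu z_k$ define
a coaction $\delta \colon P \to P \odot Q_0$. Call $a \in P$ \emph{invariant}
if $\delta (a) = a \otimes 1$. The map $E = (\id \otimes h) \circ \delta$ is a
selfadjoint projection onto the invariant elements, and $E (P_n) \subset P_n$.
If $\delta (r) = \sum_i r_i \otimes q_i$, then
$r (u \bu z) = \sum_i r_i (u) \otimes q_i$. Consequently
\begin{equation}\label{Eq:Eval}
E (r) (u) = (\id \otimes h) (r (u \bu z)), \qquad
r (u \bu z \bu z) = (\id \otimes \Delta) (r (u \bu z)),
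\end{equation}
and $a (u \bu z) = a (u) \otimes 1$ for invariant $a$. The first formula shows
that $E$ is contractive for $\| \cdot \|_{\max}$.

An \emph{expansion} of $r \in P$ is an expression $r = \sum_i \zeta_i w_i$,
with $\zeta_i \in \C$, in which each $w_i$ is a nonempty product of letters. A
letter is either an entry of some $X_k$ or $X_k^*$, or a selfadjoint
contraction in $B$. Letters of the second kind are called
\emph{coefficients}. The \emph{weight} of the expansion is
$\sum_i | \zeta_i | \cdot \mathrm{length} (w_i)$. It is at least
$\| r \|_{\max}$. If the value of each letter is replaced by a contraction
within $\ep$ of it, the value of the expansion changes by at most $\ep$ times
the weight.

By Theorem~\ref{T:Known}(\ref{K:1}), we may fix unital embeddings
\[
B \subset D, \qquad Q \oplus \C \subset D',
\]
where $D$ and $D'$ are copies of $\Ot$. Set
$\tz_k = (z_k, 1) \in M_{d_k} (Q \oplus \C)$. We regard $D'$ as the first factor
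of $D'' = D' \otimes \Ot \otimes \Ot$, and $B$ as a subalgebra of the first
factor of $D \otimes D''$.

\begin{dfn}\label{D:Abs}
Let $F \subset B$ be a finite set of selfadjoint contractions, let $u$ be an
$n$-frame in $B$, and let $\eta > 0$. The pair $(F, u)$ is
\emph{$\eta$-absorbing} if there is a ucp map
$\varphi \colon D \to D \otimes D'$ such that:
\begin{enumerate}
\item
$\| \varphi (b) - b \otimes 1 \| < \eta$ and
$\| \varphi (b^2) - b^2 \otimes 1 \| < \eta$ for all $b \in F$.
\item
$\| \varphi (u_k) - u_k \bu \tz_k \| < \eta$ for $1 \leq k \leq n$.
\end{enumerate}
\end{dfn}

In the next lemma it is essential that $\eta$ depends on nothing but $\ep$.

\begin{lem}\label{L:Path}
For every $\ep > 0$ there is $\eta > 0$ with the following property. If
$(F, u)$ is $\eta$-absorbing, then there is a continuous path of unitaries
$v (t) \in D \otimes D''$, for $t \in [0, 1]$, such that $v (0) = 1$ and:
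\begin{enumerate}
\item
$\| v (t)^* b v (t) - b \| < \ep$ for all $b \in F$ and $t \in [0, 1]$.
\item
$\| v (1)^* u_k v (1) - u_k \bu \tz_k \| < \ep$ for all $k$.
\end{enumerate}
\end{lem}

\begin{proof}
By Theorem~\ref{T:Known}(\ref{K:4}), there is a path of unitaries
$\Omega_t \in C (\T) \otimes \Ot$ from $1$ to the function
$\zeta \mapsto \zeta 1$. For a unitary $w$ in a C*-algebra $C$, functional
calculus in the first variable gives a path $\Omega_t (w) \in C \otimes \Ot$
from $1$ to $w \otimes 1$. The $\Omega_t$ can be uniformly approximated by
finitely many Laurent polynomials with coefficients in $\Ot$. So there is
$\ep_0 \in (0, \ep)$, independent of $C$, such that $\| b \| \leq 1$ and
$\| [w, b] \| \leq \ep_0$ imply $\| [\Omega_t (w), b \otimes 1] \| < \ep$ for all
$t$. Choose $\eta$ so that $\kappa = (3 \eta)^{1/2}$ satisfies
$10 \kappa \leq \ep_0$.

Let $\varphi$ be as in Definition~\ref{D:Abs}. Let $\chi$ be a state on $D'$
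which extends the character $(q, \zeta) \mapsto \zeta$ of $Q \oplus \C$. Below,
$(y, y')$ runs through the pairs $(b \otimes 1, b \otimes 1)$ for $b \in F$ and
the pairs $(u_k \otimes 1, u_k \bu \tz_k)$. The ucp map
$\varphi \circ (\id \otimes \chi)$ on $D \otimes D'$ sends $y$ to within $\eta$
of $y'$, and $y^* y$ to within $\eta$ of $y'^* y'$. The ucp map
$c \mapsto (\id \otimes \chi) (c) \otimes 1$ sends $y'$ to $y$ and $y'^* y'$ to
$y^* y$. By Theorem~\ref{T:Known}(\ref{K:2}), compressions by suitable
isometries $s_1, s_2 \in D \otimes D'$ do the same two things to within $\eta$.
Expanding $(y s_1 - s_1 y')^* (y s_1 - s_1 y')$ and its analog for $s_2$, we get
\[
\| y s_1 - s_1 y' \| \leq \kappa, \qquad \| y' s_2 - s_2 y \| \leq \kappa.
\]
The same estimates hold for $(y^*, y'^*)$, because $y$ and $y'$ are both
selfadjoint or both unitary. In particular,
$\| [s_1 s_1^*, y] \| \leq 2 \kappa$ and $\| [s_2 s_2^*, y'] \| \leq 2 \kappa$.

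Let $c_1, c_2$ be the standard generators of the last factor of
$D \otimes D' \otimes \Ot$. The columns
\[
W_1 = \begin{pmatrix} 1 + (c_1^* - 1) s_1 s_1^* \\ c_2^* s_1^* \end{pmatrix},
\qquad
W_2 = \begin{pmatrix} c_2^* s_2^* \\ 1 + (c_1^* - 1) s_2 s_2^* \end{pmatrix}
\]
satisfy $W_i^* W_i = 1$ and $W_i W_i^* = 1_2$. By the estimates above,
\[
\| W_1 y - \diag (y, y') W_1 \| \leq 5 \kappa, \qquad
\| W_2 y' - \diag (y, y') W_2 \| \leq 5 \kappa.
\]
So the unitary $w = W_1^* W_2$ satisfies
$\| y w - w y' \| \leq 10 \kappa \leq \ep_0$. Take $v (t) = \Omega_t (w)$.
\end{proof}

\section{Doubling a path of frames}\label{Sec:Step}

The first lemma of this section turns any path from $u$ to $u \bu \tz$ into
frames in $B$ which are absorbing to any desired accuracy. Combined with
Lemma~\ref{L:Path}, it gives the induction. Set
\[
R = C ([0, 1], D \otimes D''), \qquad
I = \{ f \in R \colon f (0) = f (1) \in B \}.
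\]
Both contain $B$ as constant functions.

\begin{lem}\label{L:Double}
Let $u$ be an $n$-frame in $B$, and let $y$ be an $n$-frame in $R$ with
$y (0) = u$ and $y (1) = u \bu \tz$. Then there are $n$-frames $w^m$ in $B$ and
ucp maps $\tau_m \colon I \to B$ such that:
\begin{enumerate}
\item\label{Db:1}
The maps $\tau_m$ are asymptotically multiplicative and asymptotically
isometric, and $\tau_m (b) \to b$ for $b \in B$.
\item\label{Db:2}
If $a \in P_n$ is invariant, then $a (y) \in I$ and
$\| a (w^m) - \tau_m (a (y)) \| \to 0$.
\item\label{Db:3}
If $r \in P_n$ and $x \in I$, then
\[
\limsup_{m \to \infty} \| \tau_m (x) \, r (w^m \bu z) \, \tau_m (x) \|
\leq \| x \, r (y \bu z) \, x \|.
\]
\item\label{Db:4}
Let $f_1, \ldots, f_l \in I$ and $b_{1, m}, \ldots, b_{l, m} \in B$ be
selfadjoint contractions with $\| b_{i, m} - \tau_m (f_i) \| \to 0$. Then, for
each $\eta > 0$, the pair $(\{ b_{1, m}, \ldots, b_{l, m} \}, w^m)$ is
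$\eta$-absorbing for all large $m$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $K = D \otimes D'' \otimes D''$, and let $Z$, $\theta_m$, and $\sigma_m$ be
as in Proposition~\ref{P:Return}. For $j = 1, 2$, let $c \mapsto c^{[j]}$ be the
embedding of $D \otimes D''$ in $K$ which uses the $j$th copy of $D''$. For
$f \in I$ and $t \in [0, 1]$, define
\begin{align*}
\hat{f} (t) & = f (t)^{[1]}, & \hat{f} (1 + t) & = f (t)^{[2]}, \\
\hat{y}_k (t) & = y_k (t)^{[1]}, &
\hat{y}_k (1 + t) & = y_k (t)^{[2]} \, \tz_k^{[1]}.
\end{align*}
The boundary conditions make the two definitions agree at~$1$. So
$f \mapsto \hat{f}$ is an embedding of $I$ in $Z$ which fixes $B$, and $\hat{y}$
is a frame in $Z$. Set $\tau_m (f) = \theta_m (\hat{f})$. Since
$\theta_m (\hat{y}_k)$ is asymptotically unitary, there are frames $w^m$ in $B$
with $\| w^m_k - \theta_m (\hat{y}_k) \| \to 0$. Part~(\ref{Db:1}) is clear.
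Moreover, for $r \in P_n$,
\begin{equation}\label{Eq:Asymp}
r (w^m) - \theta_m (r (\hat{y})) \to 0, \qquad
r (w^m \bu z) - (\theta_m \otimes \id) (r (\hat{y} \bu z)) \to 0.
\end{equation}
The second relation follows from the first by writing $\delta (r)$ as a finite
sum of elementary tensors.

If $a$ is invariant, its value does not change when a frame is twisted by
$\tz$. Hence $a (y (1)) = a (u) = a (y (0))$ and
$a (\hat{y}) = \widehat{a (y)}$. With~(\ref{Eq:Asymp}), this
proves~(\ref{Db:2}).

Let $C \subset Z$ be the C*-algebra generated by all $\hat{f}$ and the entries
of the $\hat{y}_k$. On $[1, 2]$, these functions use only the subalgebra
$Q \oplus \C$ of the first copy of $D''$. Restriction to the two halves of
$[0, 2]$ therefore embeds $C$ in $R \oplus R \oplus (R \otimes Q)$, with
\[
\hat{f} \mapsto (f, \, f, \, f \otimes 1), \qquad
\hat{y} \mapsto (y, \, y, \, y \bu z).
\]
Let $\nu \colon C \to R \otimes Q$ be the last coordinate. Consider the
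homomorphism
\[
\kappa = (\nu, \, \nu, \, (\id \otimes \Delta) \circ \nu) \colon
C \to \big( R \oplus R \oplus (R \otimes Q) \big) \otimes Q.
\]
It satisfies
\[
\kappa (\hat{f}) = \hat{f} \otimes 1, \qquad
\kappa (\hat{y}) = \hat{y} \bu z, \qquad
\| \kappa (c) \| = \| \nu (c) \|.
\]
In particular, $\kappa (C) \subset C \otimes Q$. Taking
$c = \hat{x} \, r (\hat{y}) \, \hat{x}$ gives
\[
\| \hat{x} \, r (\hat{y} \bu z) \, \hat{x} \| = \| x \, r (y \bu z) \, x \|.
\]
Since $\theta_m \otimes \id$ is contractive and asymptotically multiplicative,
(\ref{Db:3}) follows from~(\ref{Eq:Asymp}).

For~(\ref{Db:4}), set
$\tilde{\kappa} = (\kappa, \id) \colon C \to C \otimes (Q \oplus \C)$. The ucp
map $(\theta_m \otimes \id) \circ \tilde{\kappa}$ takes values in the nuclear
algebra $D \otimes D'$, so it factors approximately through matrix algebras. By
Arveson's extension theorem, there is a ucp map
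$\psi_m \colon C ([0, 2], K) \to D \otimes D'$ which agrees with it to within
$1 / m$ on $\hat{f}_i$, $\hat{f}_i^2$, and $\hat{y}_k$. Set
$\varphi_m = \psi_m \circ \sigma_m |_D$. For each of these elements $c$,
Proposition~\ref{P:Return}(3) gives
\[
\varphi_m (\theta_m (c)) - (\theta_m \otimes \id) (\tilde{\kappa} (c)) \to 0.
\]
The second term is $\theta_m (c) \otimes 1$ in the first two cases, and is
$\theta_m (\hat{y}_k) \bu \tz_k$ in the third. Since $b_{i, m}$, $b_{i, m}^2$,
and $w^m_k$ are asymptotic to $\theta_m (\hat{f}_i)$, $\theta_m (\hat{f}_i^2)$,
and $\theta_m (\hat{y}_k)$, the map $\varphi_m$ satisfies
Definition~\ref{D:Abs} for large $m$.
\end{proof}

We now fix the data for the induction. Let $n_0 \geq 0$. Set $r_0 = 0$, and let
$r_1, r_2, \ldots$ be selfadjoint elements with $r_j \in P_{\max (j, n_0)}$. Set
\[
a_j = E (r_j), \qquad r_j^{\circ} = r_j - a_j,
\]
and choose expansions of these elements in $P_{\max (j, n_0)}$. Let $F_n^0$ be
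the finite set of coefficients used for $j \leq n$, and let $L_n \geq 1$ bound
the corresponding weights. For $n \geq n_0$ and an $n$-frame $u$ in $B$, set
\[
F_n (u) = F_n^0 \cup \{ L_n^{-1} a_j (u) \colon j \leq n \}.
\]
This is a finite set of selfadjoint contractions.

\begin{prp}\label{P:Sequence}
Let $u^{n_0}$ be an $n_0$-frame in $B$ such that
$(F_{n_0} (u^{n_0}), u^{n_0})$ is $\eta$-absorbing for every $\eta > 0$. (This
is automatic for $n_0 = 0$.) Then there are $n$-frames $u^n$ in $B$ for
$n > n_0$, and positive contractions $x_n \in B$ for $n \geq n_0$, such that,
for all $n \geq n_0$:
\begin{enumerate}
\item\label{S:1}
$\| a_j (u^{n + 1}) - a_j (u^n) \| < 2^{-n}$ for $j \leq n$.
\item\label{S:2}
$\| x_j \, r_j^{\circ} (u^{n + 1} \bu z) \, x_j \|
 < \| x_j \, r_j^{\circ} (u^n \bu z) \, x_j \| + 2^{-n}$ for $n_0 \leq j < n$.
\item\label{S:3}
$\| x_n \, r_n^{\circ} (u^{n + 1} \bu z) \, x_n \| < 2^{-n}$.
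\item\label{S:4}
$\| x_n a_n (u^n) x_n \| > \| a_n (u^n) \| - 2^{-n}$.
\end{enumerate}
\end{prp}

\begin{proof}
Set $\ep_n = 2^{-n} / (4 L_n)$, and let $\eta_n$ be the number which
Lemma~\ref{L:Path} assigns to $\ep_n$. These numbers are fixed before the
construction begins. The inductive hypothesis is that $(F, u)$ is
$\eta_n$-absorbing, where
\[
u = u^n, \qquad F = F_n (u^n) \cup \{ x_j \colon n_0 \leq j < n \}.
\]
It holds for $n = n_0$. Assume it for some $n$.

Step~1: We construct a path of frames. Let $v$ be the path given by
Lemma~\ref{L:Path}, reparametrized to be constant on $[\frac{1}{3}, 1]$. For
$k \leq n$, set $y_k (t) = v (t)^* u_k v (t)$ on $[0, \frac{1}{3}]$. On
$[\frac{1}{3}, \frac{2}{3}]$, let $y_k$ follow the short exponential path from
$v (1)^* u_k v (1)$ to $u_k \bu \tz_k$. On $[\frac{2}{3}, 1]$, let it be
constant. Then $\| y_k (t) - v (t)^* u_k v (t) \| < \ep_n$ for all $t$. Extend
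$u$ to an $(n + 1)$-frame by setting $u_{n + 1} = 1$. Using
Theorem~\ref{T:Known}(\ref{K:4}), let $y_{n + 1}$ be any unitary path from $1$
to $1 \bu \tz_{n + 1}$ which is constant on $[\frac{2}{3}, 1]$.

Suppose $r \in P_n$ has an expansion of weight at most $L$ with coefficients in
$F$. Comparing the values letter by letter gives
\[
\| r (y (t)) - v (t)^* r (u) v (t) \| \leq L \ep_n, \qquad
\| r (y (t) \bu z) - v (t)^* r (u \bu z) v (t) \| \leq L \ep_n.
\]
Apply the first estimate to $a_j$, and use $L_n^{-1} a_j (u) \in F$. For
$j \leq n$, this gives
\begin{equation}\label{Eq:Inv}
\| a_j (y) - a_j (u) \| \leq 2 L_n \ep_n < 2^{-n}.
\end{equation}
Apply the second estimate to $x_j r_j^{\circ} x_j$, which has an expansion of
weight at most $3 L_n$. For $n_0 \leq j < n$, this gives
\begin{equation}\label{Eq:Old}
\| x_j \, r_j^{\circ} (y \bu z) \, x_j \|
< \| x_j \, r_j^{\circ} (u \bu z) \, x_j \| + 2^{-n}.
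\end{equation}

Step~2: We construct a model for $x_n$. Extend the state
$(q, \zeta) \mapsto h (q)$ of $Q \oplus \C$ to a state $\tilde{h}$ on $D'$. The
element $c = r_n^{\circ} (u \bu \tz \bu z)$ lies in
$B \odot (Q \oplus \C) \odot Q$. By~(\ref{Eq:Eval}) and invariance of $h$,
\[
(\id \otimes \tilde{h} \otimes \id) (c)
= (\id \otimes h \otimes \id) \big( r_n^{\circ} (u \bu z \bu z) \big)
= E (r_n^{\circ}) (u) \otimes 1 = 0.
\]
Apply Theorem~\ref{T:Known}(\ref{K:2}) to the map $\tilde{h} (\cdot) 1$ on $D'$,
and take the range projection of a suitable isometry. We get a nonzero
projection $p \in D'$ with
$\| (1 \otimes p \otimes 1) c (1 \otimes p \otimes 1) \| < 2^{-n}$. Let
$g \colon [0, 1] \to [0, 1]$ be continuous, supported in $(\frac{2}{3}, 1)$,
and of norm~$1$. Define $x \in I$ by $x (t) = g (t) (1 \otimes p)$. Since
$y = u \bu \tz$ on the support of $g$, we have
\begin{equation}\label{Eq:New}
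\| x \, r_n^{\circ} (y \bu z) \, x \| < 2^{-n}, \qquad
\| x b x \| = \| b \| \quad \text{for all } b \in B.
\end{equation}

Step~3: We return to $B$. Apply Lemma~\ref{L:Double} to the $(n + 1)$-frames
$u$ and $y$, and set $u^{n + 1} = w^m$ and $x_n = \tau_m (x)$ for a large $m$.
Condition~(\ref{S:1}) follows from~(\ref{Eq:Inv}) and the first two parts of
that lemma. Condition~(\ref{S:2}) follows from~(\ref{Eq:Old}) and
Lemma~\ref{L:Double}(\ref{Db:3}), applied to $x_j r_j^{\circ} x_j \in P_n$ and
$1 \in I$. Conditions (\ref{S:3}) and~(\ref{S:4}) follow from~(\ref{Eq:New})
and Lemma~\ref{L:Double}(\ref{Db:3}) and~(\ref{Db:1}).

The finite set for the next stage consists of the fixed elements of
$F_{n + 1}^0 \cup \{ x_j \colon n_0 \leq j < n \}$, the elements
$L_{n + 1}^{-1} a_j (w^m)$ for $j \leq n + 1$, and $\tau_m (x)$. These are
asymptotic to the images under $\tau_m$ of selfadjoint contractions in $I$,
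namely constants, $L_{n + 1}^{-1} a_j (y)$, and $x$. By
Lemma~\ref{L:Double}(\ref{Db:4}), the inductive hypothesis holds at stage
$n + 1$ when $m$ is large enough.
\end{proof}

\section{Simple C*-algebras with prescribed fixed point algebra}\label{Sec:Main}

We now pass to the limit. Part~(\ref{M:3}) of the theorem says that
$B \subset A$ is C*-irreducible in the sense of~\cite{Rr2}.
Part~(\ref{M:2}) implies that the action is free.

\begin{thm}\label{T:Main}
Let $B$, $(Q, \Delta)$, and $z_1, z_2, \ldots$ be as in Convention~\ref{Cv}.
Then there are a simple separable unital C*-algebra $A \supset B$ and an
injective continuous coaction $\gamma \colon A \to A \otimes Q$ such that:
\begin{enumerate}
\item\label{M:1}
$\{ a \in A \colon \gamma (a) = a \otimes 1 \} = B$.
\item\label{M:2}
There are unitaries $U_k \in M_{d_k} (A)$ with $\gamma (U_k) = U_k \bu z_k$.
\item\label{M:3}
Every C*-algebra between $B$ and $A$ is simple, and $B' \cap A = \C$.
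\item\label{M:4}
The homomorphism $b \mapsto U_k b U_k^*$ maps $B$ into $M_{d_k} (B)$, and is
approximately unitarily equivalent there to the diagonal embedding.
\end{enumerate}
\end{thm}

\begin{proof}
Choose the $r_j$ so that every tail of the sequence is
$\| \cdot \|_{\max}$-dense in the selfadjoint part of $P$. Let $u^n$ and $x_n$
be as in Proposition~\ref{P:Sequence}. One may take $n_0 = 0$, but the argument
works for any admissible initial frame. Define a homomorphism
\[
\Phi \colon P \to (B \otimes Q)_{\infty}, \qquad
\Phi (r) = \big( r (u^n \bu z) \big)_n.
\]
The terms are defined for all large $n$, and
$\| \Phi (r) \| \leq \| r \|_{\max}$. Let $A$ be the closure of $\Phi (P)$. It
contains $B$ as the constant sequences $b \otimes 1$.

By Proposition~\ref{P:Sequence}(\ref{S:1}), the sequence $(a_j (u^n))_n$
converges in $B$. So $\Phi (a_j) \in B$, and
\begin{equation}\label{Eq:Limit}
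\| \Phi (a_j) - a_j (u^n) \| \leq 2^{1 - n}
\quad \text{for } n \geq \max (j, n_0).
\end{equation}
By density and contractivity of $E$, we get $\Phi (E (r)) \in B$ for all
$r \in P$.

Since $Q$ is exact, the canonical map
$(B \otimes Q)_{\infty} \otimes Q \to (B \otimes Q \otimes Q)_{\infty}$ is well
defined and injective. By~(\ref{Eq:Eval}), it sends
$(\Phi \otimes \id) (\delta (r))$ to the image of $\Phi (r)$ under the isometric
map induced by $\id \otimes \Delta$. Therefore
\[
\gamma (\Phi (r)) = (\Phi \otimes \id) (\delta (r))
\]
extends to an injective unital homomorphism $\gamma \colon A \to A \otimes Q$.
It inherits coassociativity from $\delta$. Also,
$\gamma (A) (1 \otimes Q)$ has dense span, because $\delta (P) (1 \otimes Q_0)$
spans $P \odot Q_0$.

The map $E_A = (\id \otimes h) \circ \gamma$ satisfies
$E_A \circ \Phi = \Phi \circ E$, so it is a conditional expectation onto $B$. It
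is faithful because $\gamma$ is injective and $h$ is faithful. Elements fixed
by $\gamma$ are fixed by $E_A$, which gives~(\ref{M:1}). For~(\ref{M:2}), take
$U_k = \Phi (X_k)$. The entries of $X_k b X_k^*$ are invariant, so their images
under $\Phi$ are in $B$. This says that $u^n_k b (u^n_k)^*$ converges to
$U_k b U_k^*$ in $M_{d_k} (B)$, which is~(\ref{M:4}).

It remains to prove~(\ref{M:3}). Parts (\ref{S:2})--(\ref{S:4}) of
Proposition~\ref{P:Sequence}, together with~(\ref{Eq:Limit}), give
\[
\| x_n \Phi (r_n^{\circ}) x_n \| \leq 2^{1 - n}, \qquad
\| x_n \Phi (a_n) x_n \| \geq \| \Phi (a_n) \| - 5 \cdot 2^{-n}.
\]
Let $a \in A$ be positive and nonzero, scaled so that $\| E_A (a) \| = 1$.
Approximate $a$ by $\Phi (r_n)$ with $n$ large. Then $x = x_n$ and
$b = x E_A (a) x \in B_{+}$ satisfy
\[
\| x a x - b \| < \tfrac{1}{4}, \qquad \| b \| > \tfrac{1}{2}.
\]
Choose a continuous function $f \geq 0$ which vanishes on $[0, \frac{1}{2}]$
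and has $f (b) \neq 0$. As $B$ is simple and unital, there are finitely many
$e_i \in B$ with $\sum_i e_i^* f (b) b f (b) e_i = 1$. Set $c_i = f (b) e_i$.
Then $\sum_i c_i^* b c_i = 1$ and $\sum_i c_i^* c_i \leq 2$. Hence
\[
\Big\| \sum_i c_i^* x a x c_i - 1 \Big\| \leq \tfrac{1}{2}.
\]
Since $x c_i \in B$, the element $a$ is full in every intermediate C*-algebra
which contains it. So all intermediate algebras, including $A$, are simple.
Finally, a selfadjoint element $a \in B' \cap A$ is central in the simple
unital algebra $C^* (B, a)$, and is therefore a scalar.
\end{proof}

\section{Outer actions of compact, discrete, and finite groups}\label{Sec:Groups}

In this last section we specialize Theorem~\ref{T:Main} to groups, and explain
two ways in which the conclusions cannot be improved. An action or cocycle
action is called outer if no element other than the identity acts by an inner
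automorphism. We continue to assume that $B$ is an infinite dimensional simple
separable unital exact C*-algebra.

\begin{cor}\label{C:Compact}
Let $G$ be a compact metrizable group. Then there is a continuous outer action
$\alpha$ of $G$ on a simple separable unital C*-algebra $A$ such that
$A^{\alpha} = B$ and $B' \cap A = \C$. If $G$ is finite, then $B$ is stably
isomorphic to $C^* (G, A, \alpha)$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{T:Main} with $Q = C (G)$, and set
$\alpha_g (a) = \gamma (a) (g)$. Suppose $\alpha_g = \Ad (w)$. Then $w$ commutes
with $B$, so it is a scalar and $\alpha_g = \id$. Since
$\alpha_g (U_k) = U_k z_k (g)$, we get $z_k (g) = 1$ for all $k$. Thus $g = 1$.

If $G$ is finite, the crossed product is simple by Theorem~3.1 of~\cite{Ks}.
It is then strongly Morita equivalent to $A^{\alpha}$ by Proposition~4.7
of~\cite{Ph}. Both algebras are separable, so they are stably isomorphic.
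\end{proof}

For the remaining results, take $Q = C^*_{\mathrm{r}} (\Gamma)$. Say that
$a \in A$ has \emph{degree} $g$ if $\gamma (a) = a \otimes \lambda_g$. The
elements of degree~$1$ are exactly those of $B$. Any unitary $U$ of degree $g$
therefore normalizes $B$. If $g \neq 1$, the resulting automorphism of $B$ is
outer. Indeed, if it were $\Ad (b)$ with $b \in B$, then $b^* U$ would lie in
$B' \cap A = \C$, and $U$ would have degree~$1$.

\begin{cor}\label{C:Discrete}
Let $\Gamma$ be a countable exact group. Then $\Gamma$ has an outer cocycle
action on $B$ by approximately inner automorphisms. In particular, $\Gamma$
embeds in $\Out (B)$. Moreover, $\Gamma$ has an outer action on
$B \otimes \Kc (l^2 (\Gamma))$.
\end{cor}

\begin{proof}
Theorem~\ref{T:Main} provides a unitary $U_g$ of each degree $g$, and we may
take $U_1 = 1$. The automorphisms $\alpha_g = \Ad (U_g) |_B$ and the unitaries
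$U_g U_s U_{g s}^* \in B$ form a cocycle action. It is outer by the observation
above, and each $\alpha_g$ is approximately inner by
Theorem~\ref{T:Main}(\ref{M:4}).

The last statement is the stabilization trick of~\cite{PR}. Let $e_{s, t}$ be
the standard matrix units. The unitaries
$W_g = \sum_s U_{g s} U_s^* \otimes e_{g s, s}$ form a representation of
$\Gamma$, and $W_g (U_g^* \otimes 1)$ is a multiplier of
$B \otimes \Kc (l^2 (\Gamma))$. So $g \mapsto \Ad (W_g)$ is an action on this
algebra, and $\Ad (W_g)$ is an inner perturbation of $\alpha_g \otimes \id$. A
unitary multiplier which implements $\alpha_g \otimes \id$ commutes with
$1 \otimes \Kc (l^2 (\Gamma))$, and so lies in $B \otimes 1$. This forces
$g = 1$.
\end{proof}

\begin{thm}\label{T:Genuine}
Let $G$ be a finite group, and suppose that $C^* (G)$ embeds unitally in $B$.
Then $G$ has an outer action on $B$ by approximately inner automorphisms. The
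hypothesis holds for every $G$ if $B$ has Property~(SP), and for
$G = \Z / 2 \Z$ if $B$ has a projection other than $0$ and~$1$.
\end{thm}

\begin{proof}
Let $\pi \colon C^* (G) \to B$ be a unital embedding. Take $Q = C^* (G)$ and
$z_k = \lambda_{g_k}$, where the first $\card (G)$ terms of the sequence
$(g_k)$ list $G$. For those terms, write $X_{g_k}$ for $X_k$. Choose
$n_0 \geq 2 \, \card (G)^2 + 6$. Let $r_1, \ldots, r_{n_0}$ consist of the real
and imaginary parts of the invariant elements $X_g X_s X_{g s}^*$, padded with
zeros. Their expansions need no coefficients. Choose the later $r_j$ as in the
proof of Theorem~\ref{T:Main}.

Set $u^{n_0}_k = \pi (g_k)$. Then $F_{n_0} (u^{n_0})$ consists of scalars. Since
$\pi$ is injective, $\pi (g) \mapsto \pi (g) \otimes (\lambda_g, 1)$ defines a
homomorphism between finite dimensional C*-algebras. By Arveson's extension
theorem, it extends to a ucp map $D \to D \otimes D'$. So the hypothesis of
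Proposition~\ref{P:Sequence} holds. The proof of Theorem~\ref{T:Main} gives
unitaries $U_g = \Phi (X_g)$ of degree $g$, and~(\ref{Eq:Limit}) gives
\[
\| U_g U_s - U_{g s} \| \leq 2^{2 - n_0} < \tfrac{1}{8}.
\]

We correct these to a representation. Let $M$ be the C*-algebra of
$G \times G$ matrices over $A$ whose $(s, t)$ entry has degree $s^{-1} t$. It
is normalized by the left translation matrices $\ell_g$. Let $Y$ be the column
with entries $\card (G)^{-1/2} U_s^*$. Then $Y^* Y = 1$, the projection
$e = Y Y^*$ is in $M$, and $\| \ell_g Y - Y U_g \| < \frac{1}{8}$. Hence
$\| \ell_g e \ell_g^* - e \| < \frac{1}{4}$. Averaging over $G$ and applying
functional calculus, we get a projection $e' \in M$ which commutes with every
$\ell_g$ and satisfies $\| e' - e \| < \frac{1}{2}$. Set
\[
Y' = e' Y (Y^* e' Y)^{-1/2}, \qquad U_g' = Y'^* \ell_g Y'.
\]
Then $Y'^* Y' = 1$ and $Y' Y'^* = e'$, so $g \mapsto U_g'$ is a unitary
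representation. The entry $Y_s'$ has degree $s^{-1}$, so
$U_g' = \sum_s (Y_{g s}')^* Y_s'$ has degree $g$. Therefore
$g \mapsto \Ad (U_g') |_B$ is an outer action. Its automorphisms are
approximately inner because $U_g' U_g^* \in B$.

If $B$ has Property~(SP), then Lemma~1.10 of~\cite{Ph} gives a possibly
nonunital copy of $M_{\card (G)}$ in $B$. The regular representation in this
copy, plus the trivial representation on the complement of its identity,
embeds $C^* (G)$ in $B$. The statement about $\Z / 2 \Z$ is clear.
\end{proof}

\begin{rmk}\label{R:NoRokhlin}
Outerness cannot be replaced by the tracial Rokhlin property, even after
passing to matrices. Take $B = C^*_{\mathrm{r}} (F_2)$. It has no nontrivial
projections, so $M_n (B)$ does not have Property~(SP) (Lemma~1.11
of~\cite{Ph}). By Lemma~1.13 of~\cite{Ph}, an action of a finite group
$G \neq \{ 1 \}$ on $M_n (B)$ with the tracial Rokhlin property would have the
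Rokhlin property. This would give approximately central projections with trace
close to $1 / \card (G)$. No such projections exist, since the free group
factor does not have property~$\Gamma$.
\end{rmk}

\begin{rmk}\label{R:Cocycle}
Suppose that $B$ has no nontrivial projections and that $\Gamma \neq \{ 1 \}$ is
finite. Then the particular cocycle action of Corollary~\ref{C:Discrete} cannot
be perturbed to an action. Indeed, the trivial character of $\Gamma$ induces a
unital homomorphism $A \to B_{\infty}$, which is injective because $A$ is
simple. So $A$ has no nontrivial projections, and contains no copy of
$C^* (\Gamma)$. We do not know whether a different construction gives outer
actions of finite groups on every such $B$.
\end{rmk}

\end{document}
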